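\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\bar{\mathbb Q}_\ell}
\newcommand{\Qp}{\bar{\mathbb Q}_p}
\newcommand{\mr}{\mathrm}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gmot}{G_{\mathrm{mot}}}

\title{The Tate conjecture for powers of abelian varieties\\ of dimension at most five in positive characteristic}
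\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Tate conjecture for all powers of an abelian variety of dimension at most five over a finitely generated field of characteristic $p$. We also show that every fourfold of Mumford type over such a field is isogenous to the reduction of a Mumford fourfold of characteristic zero, which answers a question of Broe and Jiang. The algebraic cycles come from recent theorems on Weil classes, CM abelian varieties and Kuga--Satake correspondences.
\end{abstract}

\noindent 2020 Mathematics Subject Classification: Primary 14C25; Secondary 11G10, 14F30, 14L05.

\noindent Keywords and Phrases: Tate conjecture, abelian fivefolds, fourfolds of Mumford type, monodromy groups, $p$-divisible groups.

\section{Introduction}

Let $A$ be an abelian variety over a finitely generated field $K$ of characteristic $p$, and let $\ell\neq p$ be a prime. The Tate conjecture predicts that the Galois invariants of $H^{2i}(A_{\bar K},\Q_\ell(i))$ are spanned by algebraic classes. The case of divisors is due to Tate, Zarhin and Mori (see \cite{zar}), and it settles dimension at most three. Over finite fields the conjecture was proved for fourfolds by Broe \cite{bro}, for fivefolds and for powers of fourfolds by Li \cite{li1,li2}, and then in every dimension in \cite{oai1}. Over function fields, Jiang \cite{jia} treated ordinary fourfolds, and Broe and Jiang \cite{bj} treated all fourfolds. Their theorem concerns the fourfold itself, and not its powers. In this paper we prove the conjecture for $A^m$ whenever $\dim A\leq 5$ and $m\geq 1$.

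In section \ref{sec2}, we determine the geometric monodromy groups in dimension at most five, see Theorem \ref{thm-class}. In dimension at most four this is due to Broe and Jiang, and we use their idea that the Lie algebra of the $p$-adic monodromy group is an isocrystal whose slopes obey integrality conditions. We combine it with the Galois action on a Frobenius torus in the sense of Serre.

In section \ref{sec3}, we study fourfolds whose monodromy is the triple tensor product representation of $\SL_2^3$. Their powers carry Tate classes which are not generated by divisors. Broe and Jiang expect a Mumford--Tate conjecture in characteristic $p$ to hold for these fourfolds, and leave it open in a footnote to their main theorem on that conjecture. We prove it in Theorem \ref{thm-mum}, for every $p$ and every Newton polygon. The strategy of lifting a proper curve along with a $p$-divisible group of height two is due to Xia \cite{xia1,xia2}, who assumes among other things that the Kodaira--Spencer map is an isomorphism. The point here is that a nonzero Kodaira--Spencer map is enough, and that this can always be arranged. We also use techniques of Krishnamoorthy \cite{kri} for isocrystals of rank two.

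In section \ref{sec4}, we prove the Tate conjecture, see Theorem \ref{thm-tate}. We construct no new cycles in characteristic zero. Instead we reduce to three recent results \cite{mar,oai1,oai2}, which we cite as preprints and state in Theorem \ref{thm-cycles}. Sections \ref{sec2} and \ref{sec3} are independent of these three results. The appendix also records what we need about isocrystals and $p$-divisible groups.

\section{Monodromy groups}\label{sec2}

Throughout the paper, $K$ is a finitely generated field of characteristic $p$, and $k$ is an algebraic closure of $K$. We replace $K$ by finite extensions freely. Homomorphisms, isogenies and simplicity are understood over $k$. An abelian variety is called \emph{constant} if it is isogenous to one defined over $\bar\F_p$.

For an abelian variety $A$ over $K$, put $H(A)=H^1(A_k,\Ql)$. Let $G(A)\subset\mr{GL}(H(A))$ be the identity component of the Zariski closure of the Galois image, $S(A)$ its derived group, and $\mu$ its character on $\Ql(-1)$. By Tate, Zarhin and Mori, $G(A)$ is reductive with commutant $\End^0(A)\otimes\Ql$. The group $S(A)$ is the identity component of the geometric monodromy group \cite{del2}. If it is trivial, then $A$ has complex multiplication, hence is constant by Grothendieck's theorem.

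Let $B$ be simple of dimension $g$. Let $D=\End^0(B)$ have degree $d$ over its centre $E$, and put $e=[E:\Q]$. Then
\begin{equation}\label{eq-dec}
H(B)=\bigoplus_{\sigma:E\to\bar\Q}V_\sigma^{\oplus d},\qquad r:=\dim V_\sigma=2g/ed,
\end{equation}
where the $V_\sigma$ are pairwise non-isomorphic irreducible representations of $G(B)$. They remain irreducible under $S(B)$. For Albert types I and II each $V_\sigma$ carries a symplectic form with multiplier $\mu$, and for type III an orthogonal one. For type IV we have $V_{\bar\sigma}\cong V_\sigma^\vee\otimes\mu$. See \cite{mil}.

\begin{defn}
A fourfold $B$ is \emph{of Mumford type} if $S(B)$ is the image of $\SL_2^3$ in the tensor product of its three standard representations. In this case $G(B)=\Gm\cdot S(B)$.
\end{defn}

\subsection{Slopes}

Spread $A$ out to an abelian scheme $\mc A$ over a smooth geometrically connected variety $X$ over $\F_q$, with connected $\ell$-adic monodromy group. Let $\mc M$ be its overconvergent $F$-isocrystal. By Theorem \ref{thm-isoc} (1), we may compute $G(A)$, $S(A)$ and their representation using $\mc M\otimes\Qp$. For the rest of this section we do so, and we fix $\bar\Q\subset\Qp$. The decomposition (\ref{eq-dec}) holds in this setting too.

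The Lie algebra $\mf s$ of $S(A)$ is a subobject of $\End(\mc M\otimes\Qp)$. It is intrinsically attached to the Tannakian category generated by $\mc M$. Hence $\Gal(\Qp/\Q_p)$ preserves $\mf s$ and permutes its simple ideals.

By Serre's theorem on Frobenius tori (see \cite[\S4.2]{dad}), there is a closed point $x\in X$ such that the subgroup $\Gamma\subset\bar\Q^\times$ generated by the Frobenius eigenvalues of $\mc A_x$ is torsion-free, of rank equal to the rank of $G(A)$. So the Frobenius at $x$ generates a maximal torus with character group $\Gamma$. We regard weights, roots and characters of $G(A)$ as elements of $\Gamma$. The group $\Gal(\bar\Q/\Q)$ acts on $\Gamma$, and $\tau$ sends the weights of $V_\sigma$ to those of $V_{\tau\sigma}$.

The \emph{slope} of $\gamma\in\Gamma$ is $s(\gamma)=v_p(\gamma)/v_p(\#\kappa(x))$. The slopes of $V_\sigma$ lie in $[0,1]$. So the \emph{width} of $V_\sigma$, meaning the difference of its extreme slopes, is at most $1$. An ideal of $\mf s$ isomorphic to $\mf{sl}_2$ has slopes $-t,0,t$ with $t\geq0$, and we call $t$ its \emph{gap}. Finally, we call an ideal of $\mf s$ \emph{rational} if the span of its roots in $\Gamma\otimes\Q$ is stable under $\Gal(\bar\Q/\Q)$. The ideal $\mf s$ is rational, since its roots and the ratios of two weights of a common $V_\sigma$ have the same span.

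\begin{lem}\label{lem-slope}
\begin{enumerate}[(1)]
\item Let $\Gamma'\subset\Gamma$ be a Galois stable subgroup consisting of Weil numbers of weight zero. If $s(\Gamma')=0$, then $\Gamma'$ is trivial. In particular, a nonzero rational ideal has a nonzero slope.
\item Let $\mf a\subset\mf s$ be an ideal stable under $\Gal(\Qp/\Q_p)$. At any closed point, each slope of $\mf a$ times its multiplicity is an integer. This applies to every rational ideal.
\item If a nonzero rational ideal is a sum of copies of $\mf{sl}_2$, then the sum of their gaps is a positive integer.
\end{enumerate}
\end{lem}
\begin{proof}
In part (1), the elements of $\Gamma'$ have absolute value one at all places. So they are roots of unity, and $\Gamma$ is torsion-free.

In part (2), $\mf a$ descends to an $F$-isocrystal with coefficients in $\Q_p$, and the Dieudonn\'e--Manin classification applies. For $\tau\in\Gal(\Qp/\Q_p)$, the Frobenius eigenvalues of $\tau\mf a$ are the $\tau$-conjugates of those of $\mf a$. If $\mf a$ is rational, the roots of $\tau\mf a$ therefore lie in the span of the roots of $\mf a$, so $\tau\mf a=\mf a$.

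Part (3) follows from parts (1) and (2).
\end{proof}

\subsection{The classification}

\begin{prop}\label{prop-simple}
Let $B$ be a non-constant simple abelian variety of dimension $g\leq5$. Then one of the following holds.
\begin{enumerate}[(a)]
\item $B$ is of type I or II, and $S(B)=\prod_\sigma\Sp(V_\sigma)$.
\item $B$ is of type III, $E=\Q$, $g\in\{4,5\}$, and $S(B)=\SO_g$.
\item $D$ is an imaginary quadratic field, $g\in\{3,4,5\}$, and $S(B)=\SL_g$.
\item $D$ is a quartic CM field, $g=4$, and $S(B)=\SL_2\times\SL_2$.
\item $B$ is of Mumford type.
\end{enumerate}
\end{prop}
\begin{proof}
We have $r\geq2$. If $r>5$, then $D=\Q$ and $r\in\{6,8,10\}$. The image of $S(B)$ in $\SL(V_\sigma)$ is connected, semisimple and irreducible, so it occurs in the following list, where $\Sym^m$ is the image of $\SL_2$ in that symmetric power.
\[
\begin{array}{c|l}
r&\text{possible images}\\ \hline
2&\SL_2\\
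3&\SL_3,\ \Sym^2\\
4&\SL_4,\ \Sp_4,\ \SO_4,\ \Sym^3\\
5&\SL_5,\ \SO_5,\ \Sym^4\\
6&\Sp_6,\ \Sym^5,\ \SL_2\otimes\SO_3\\
8&\Sp_8,\ \Sym^7,\ \SL_2\otimes\SO_4\\
10&\Sp_{10},\ \Sym^9,\ \SL_2\otimes\SO_5,\ \SL_2\otimes\Sym^4
\end{array}
\]

We first exclude $\Sym^{r-1}$ for $r\geq3$. If it occurs for one $\sigma$, it occurs for all, since the Galois action preserves collinearity of weights. Then $\mf s$ has one simple factor, or possibly two if $r=4$. By Lemma \ref{lem-slope} (3), some $V_\sigma$ has width at least $r-1$, or at least $3/2$ if $r=4$. This is impossible.

Next we exclude $\SL_2\otimes W$ with $\dim W\in\{3,5\}$. The weight polytope is a prism, and its two bases are the only facets with a weight in their relative interior. So the Galois action preserves the pair of bases, and both simple ideals are rational. The first ideal has gap at least $1$, and the second has a nonzero slope. Thus the width exceeds $1$, a contradiction.

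Suppose that $B$ is of type I or II and not of Mumford type. Then $S(B)$ maps onto each $\Sp(V_\sigma)$. If one simple ideal acted nontrivially on both $V_\sigma$ and $V_{\sigma'}$, we would have $V_{\sigma'}\cong V_\sigma\otimes\chi$ for a character $\chi$ of $G(B)$. Comparing the symplectic forms gives $\chi^2=1$. Since $G(B)$ is connected, $\chi=1$ and $\sigma=\sigma'$. This gives (a).

For type III, the value $r=2$ is impossible because $\SO_2$ is commutative. The list then gives (b).

Suppose that $B$ is of type IV, and that the $V_\sigma$ are self-dual under $S(B)$. Then $V_{\bar\sigma}\cong V_\sigma\otimes\chi$ with $\chi\neq1$. Hence $\delta_\sigma:=(\det V_\sigma)^2\mu^{-r}=\chi^{-r}$ is nontrivial. The $\delta_\sigma$ are permuted by the Galois group, so Lemma \ref{lem-slope} (1) gives a $\sigma$ with $s(\delta_\sigma)\neq0$. The slopes of this $V_\sigma$ are symmetric about a number different from $1/2$, so its width is less than $1$.

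If $r=2$, Lemma \ref{lem-slope} (3) now shows that $\mf s$ is not simple. This forces $e=4$, and we are in case (d). If $r>2$, then $E$ is imaginary quadratic and $S(B)$ is $\Sp_4$, $\SO_4$ or $\SO_5$. As $\delta_\sigma\in\sigma(E)$ has norm one and nonzero slope, $p$ splits in $E$. So $V_\sigma$ is defined over $\Q_p$. Its slopes are $c\pm a$ and $c\pm b$, together with $c$ if $r=5$, where $0\leq b\leq a$ and $0<2a<1$. There are four cases.
\begin{itemize}
\item For $\Sp_4$ and $b<a$, the slope $2a$ of $\mf s$ has multiplicity one.
\item For $\Sp_4$ and $b=a$, the slope $2a$ of $\mf s$ has multiplicity three, and the slopes $c\pm a$ of $V_\sigma$ have multiplicity two. So $6a,4a\in\Z$.
\item For $\SO_r$ and $b>0$, the slope $a+b$ of $\mf s$ has multiplicity one.
\item For $\SO_r$ and $b=0$, the slopes $c\pm a$ of $V_\sigma$ have multiplicity one.
\end{itemize}
In each case $2a$ or $a+b$ is an integer, which is absurd. The only remaining possibility for type IV is (c).
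\end{proof}

\begin{lem}\label{lem-trans}
In case (b) with $g=4$, and in cases (d) and (e), the group $\Gal(\bar\Q/\Q)$ permutes the root lines of $\mf s$ transitively.
\end{lem}
\begin{proof}
In case (d) this holds because the $V_\sigma$ are permuted transitively. In the other two cases, the weights are the vertices of a parallelogram or a parallelepiped whose edge directions are the root lines. So the root lines are permuted. If the action is not transitive, one line is fixed. Then the corresponding ideal and its complement are both rational, and the sum of all gaps is at least $2$. But this sum is the width.
\end{proof}

\begin{thm}\label{thm-class}
Let $\dim A\leq5$, and let $B_1,\dots,B_m$ represent the isogeny classes of non-constant simple factors of $A$. Then $S(A)=\prod_iS(B_i)$, and each $S(B_i)$ is given by Proposition \ref{prop-simple}.
\end{thm}
\begin{proof}
It is enough to show that no simple ideal of $\mf s$ acts nontrivially on two of the $B_i$, say $B$ and $B'$ with $\dim B\leq\dim B'$. Here $\dim B\leq2$, so $B$ is in case (a), and the ideal is $\mf{sl}_2$ or $\mf{sp}_4$. If $B'$ is also in case (a), the argument with $\chi^2=1$ shows that $H(B)$ and $H(B')$ have a common constituent. Then $B$ and $B'$ are isogenous, a contradiction. Otherwise $B'$ is a fourfold as in Lemma \ref{lem-trans} and $B$ is an elliptic curve. The root line of $B$ is Galois stable, contrary to that lemma.
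\end{proof}

\section{Fourfolds of Mumford type}\label{sec3}

In this section $A$ is a fourfold of Mumford type, and $\mf s=\mf a_1\oplus\mf a_2\oplus\mf a_3$. We will find a $p$-divisible group of dimension one hidden in the isocrystal of $A$, and use it to lift a complete family containing $A$.

\subsection{The isocrystal}

\begin{lem}\label{lem-proper}
After a finite extension of $K$, we may take $X$ smooth and projective.
\end{lem}
\begin{proof}
Fix a polarisation and a level structure, and map $X$ to the corresponding quasi-projective moduli scheme. By de Jong's alterations, it suffices to show that the closure of the image is proper. If it is not, there is a curve over a finite field, mapping to $X$, along which $\mc A$ has bad semistable reduction at a boundary point $z$. The logarithm $N\neq0$ of the local monodromy lies in the $\ell$-adic Lie algebra $\mf{sl}_2^3$. As $N^2=0$ on the triple tensor product, $N$ lies in exactly one factor.

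The three $\ell$-adic adjoint sheaves are the only irreducible constituents of rank three of $\End(H(A))$, which has rational Frobenius polynomials. So $\mr{Aut}(\Ql)$ permutes them by passage to companions, and it does so transitively by Lemma \ref{lem-trans}. By \cite[Thm. 9.8]{del1}, their semisimplified local representations at $z$ are conjugate under $\mr{Aut}(\Ql)$. But Frobenius has weights $-2,0,2$ on the one containing $N$, and weight zero on the other two \cite[1.8.4]{del2}. This is a contradiction.
\end{proof}

Let $L/\Q_p$ be finite, and let $\mc E$ be an $F$-isocrystal with coefficients in $L$. We write $\mc N(\mc E)$ for its tensor induction to $\Q_p$, so that $\mc N(\mc E)\otimes\Qp=\bigotimes_{\tau:L\to\Qp}\tau\mc E$. If $\mc E$ has rank two, the determinant pairing gives an isomorphism
\begin{equation}\label{eq-dual}
\mc N(\mc E)^\vee\otimes\mc N(\det\mc E)\cong\mc N(\mc E).
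\end{equation}

\begin{prop}\label{prop-dec}
After replacing $X$ by a finite \'etale cover, there are an extension $L/\Q_p$ of degree $n\leq3$, an $F$-isocrystal $\mc E$ of rank two over $L$, and a unit-root $F$-isocrystal $\mc U$ over $\Q_p$ with the following properties.
\begin{enumerate}[(1)]
\item The generic slopes of $\mc E$ are $0$ and $1/n$, its Newton polygon is not constant, and $\det\mc E$ is geometrically constant.
\item $\mc M\cong\mc N(\mc E)\otimes\mc U$.
\item The isomorphism $\mc M^\vee(-1)\to\mc M$ given by a polarisation is the tensor product of (\ref{eq-dual}) and an isomorphism of unit-root $F$-isocrystals.
\end{enumerate}
\end{prop}
\begin{proof}
The gaps of the $\mf a_i$ at $x$ have positive sum, and at every closed point their sum is at most $1$. The sum over each orbit of $\Gal(\Qp/\Q_p)$ is an integer by Lemma \ref{lem-slope} (2), and the gaps within an orbit are equal. So at $x$ one orbit, say $\mf a_1,\dots,\mf a_n$, has gaps $1/n$, and the other gaps vanish. Gaps can only decrease under specialisation. Hence these are the generic gaps, and $\mf a_i$ is unit-root for $i>n$. Let $L$ be the fixed field of the stabiliser of $\mf a_1$.

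Assume that $q$ is a square. Twisting the $\ell$-adic representation by a constant character puts its image in $S(A)(\Ql)$. A small open subgroup of this image lifts to $\SL_2^3$. Pass to the corresponding cover and take crystalline companions (Theorem \ref{thm-isoc} (2)). By the Chebotarev theorem for semisimple objects we get
\[
\mc M\otimes\Qp\cong\mc E_1\otimes\mc E_2\otimes\mc E_3(-1/2),
\]
where $\mc E_i$ has rank two, trivial determinant and adjoint object $\mf a_i$. The joint monodromy group of the $\mc E_i$ is $\SL_2^3$. Two such objects with isomorphic adjoint objects differ by a character of order at most two. Each $\mc E_i$ has only finitely many Galois conjugates. So after a further cover, $\Gal(\Qp/\Q_p)$ permutes the isomorphism classes of the $\mc E_i$ as it permutes the $\mf a_i$.

After enlarging $q$, there is $c\in L$ with $v_p(c)/v_p(q)=1/2n$. Let $\mc E'$ be the twist of $\mc E_1$ by the constant object with Frobenius eigenvalue $c$. It has generic slopes $0$ and $1/n$, and it is isomorphic to each of its conjugates over $L$.

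We descend $\mc E'$ to $L$ as in \cite{kri}. At a closed point with the generic slopes, the unit-root part of the fibre has rank one. It is a character of the Galois group of the residue field, and its values are fixed by $\Gal(\Qp/L)$. So this line descends to $L$. The isomorphisms between $\mc E'$ and its conjugates are unique up to scalars. Normalise them to induce the chosen descent datum on the line. Then they satisfy the cocycle condition, and define $\mc E$. If the Newton polygon of $\mc E$ were constant, the slope filtration \cite[\S4]{ked1} would give a subobject of rank one. As $X$ is proper, this contradicts the irreducibility of $\mc E_1$. This proves (1).

Let $\mc T$ be the Tannakian category generated by the constant objects of rank one and the $\mc E_i$ with $i>n$. Then $\mc M\otimes\Qp\cong\mc N(\mc E)\otimes\mc U_1$ with $\mc U_1\in\mc T$ unit-root. The group $\SL_2^n$ acts irreducibly on $\mc N(\mc E)$ and trivially on $\mc T$. Hence
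\begin{equation}\label{eq-schur}
\mr{Hom}(\mc N(\mc E)\otimes\mc U',\mc N(\mc E)\otimes\mc U'')=\mr{Hom}(\mc U',\mc U'')\qquad(\mc U',\mc U''\in\mc T).
\end{equation}
Define $\mc U_1$ over a finite extension of $\Q_p$, and let $\mc U_2$ be its restriction of scalars to $\Q_p$. Then $\mc U_2\otimes\Qp\in\mc T$, and $\mc N(\mc E)\otimes\mc U_2$ is a power of $\mc M$. By (\ref{eq-schur}), a projector onto $\mc M$ comes from a projector of $\mc U_2$, whose image we take as $\mc U$. This proves (2), and (3) follows from (\ref{eq-schur}) as well.
\end{proof}

\subsection{Lifting a curve}

By an \emph{$\mc O_L$-module} we mean a $p$-divisible group of dimension one and height $2n$ with an action of $\mc O_L$, such that $\mc O_L$ acts on the Lie algebra through the structure map of the base. We recall their deformation theory from \cite[\S4]{dri1} and \cite[Annexe B]{far}. Let $\mc O$ be the ring of integers of the completed unramified extension of $L$ with residue field $k$, and $\pi$ a uniformiser of $L$. The universal deformation ring of an $\mc O_L$-module over $k$ is $\mc O[[z]]$. For an $\mc O_L$-module $\mc H$ over a smooth curve $C/k$, the first order deformations are governed by a line bundle $\mc L$. There is a Kodaira--Spencer map $T_C\to\mc L$, which at each point is the derivative of the classifying map.

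\begin{lem}\label{lem-curve}
There are a smooth projective connected curve $C$ over $k$, a morphism $C\to X$, a point $\eta\in C(k)$ and an $\mc O_L$-module $\mc H$ over $C$ such that:
\begin{enumerate}[(1)]
\item $\mc A_\eta$ is isogenous to $A_k$, and the monodromy group of $\mc A_C$ has identity component $S(A)$;
\item the isocrystal of $\mc H$ is $\mc E_C$;
\item the Kodaira--Spencer map of $\mc H$ is nonzero.
\end{enumerate}
\end{lem}
\begin{proof}
The geometric generic point of $X$ is a $k$-point $\eta$ of $X_k$. Let $C\subset X_k$ be a smooth complete intersection curve through $\eta$, with $C=X_k$ if $\dim X=1$. The Lefschetz theorem for fundamental groups gives (1). The locus where the Newton polygon of $\mc E$ jumps is a nonempty divisor \cite{djo}. It does not contain $\eta$, and it meets $C$ at some point $y$.

By Theorem \ref{thm-bt} (1), $\mc E_C$ is the isocrystal of a $p$-divisible group $\mc H$ of height $2n$ and dimension one. We may assume that $\mc O_L$ acts on $\mc H$. Indeed, this can be achieved over the function field by dividing by a finite subgroup, whose closure over $C$ is flat. The action on the line bundle $\mr{Lie}\,\mc H$ is through a homomorphism $\mc O_L\to H^0(C,\mc O_C)=k$, which we take as the structure map. This gives (2).

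Suppose that the Kodaira--Spencer map is zero, and let $\mr{Fr}:C\to C'$ be the relative Frobenius. At each closed point the classifying map $z=f(t)$ has $f'=0$. Hence $f(t_1)=f(t_2)$ in $k[[t_1,t_2]]/(t_1^p-t_2^p)$. The identity of $\mc H$ extends uniquely to a quasi-isogeny between the two pullbacks of $\mc H$ to $C\times_{C'}C$. By the equality just obtained, it is an isomorphism over every completed local ring. It satisfies the cocycle condition by uniqueness. So $\mc H=\mr{Fr}^*\mc H'$ for an $\mc O_L$-module $\mc H'$ over $C'$.

Let $w:C'\to C$ be the projection, so that $w\circ\mr{Fr}$ is the absolute Frobenius. Pullback by $\mr{Fr}$ is an equivalence on convergent $F$-isocrystals, so the isocrystal of $\mc H'$ is $w^*\mc E_C$. The fibre of $w^*\mc A_C$ at $\mr{Fr}(\eta)$ is a Frobenius twist of $\mc A_\eta$. Thus (1) and (2) hold for $C'$. The classifying map at $y$ is nonzero, because the Newton polygon jumps there, and this step divides its order of vanishing by $p$. So after finitely many steps we reach (3).
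\end{proof}

\begin{prop}\label{prop-curve}
The pair $(C,\mc H)$ lifts to a smooth proper formal curve $\mf C$ over $\mc O$ with an $\mc O_L$-module $\tilde{\mc H}$.
\end{prop}
\begin{proof}
Suppose that we have a lift $(C_m,\mc H_m)$ modulo $\pi^m$. Choose a lift $C_{m+1}$ of the curve $C_m$. Locally $\mc H_m$ lifts to $C_{m+1}$. The lifts have no automorphisms reducing to the identity, and they form a torsor under $\mc L$. Its class in $H^1(C,\mc L)$ is the obstruction to a global lift.

Changing $C_{m+1}$ by $\xi\in H^1(C,T_C)$ changes this class by the Kodaira--Spencer image of $\xi$, up to sign. The map $T_C\to\mc L$ is nonzero, so its cokernel has finite support, and $H^1(C,T_C)\to H^1(C,\mc L)$ is surjective. Hence the obstruction vanishes for a suitable $C_{m+1}$.
\end{proof}

\subsection{Lifting the abelian scheme}

\begin{prop}\label{prop-ab}
The formal curve $\mf C$ is the completion of a smooth projective curve $\tilde C$ over $\mc O$, and there is an abelian scheme $\tilde{\mc A}$ over $\tilde C$ whose restriction to $C$ is isogenous to $\mc A_C$.
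\end{prop}
\begin{proof}
We first make the tensor induction integral. It is given by a representation of the monoid $\mr{Res}_{L/\Q_p}M_2$ of dimension $2^n$. A comodule over a flat $\Z_p$-coalgebra is a union of finitely generated subcomodules. So this representation contains a lattice stable under the monoid scheme $\mr{Res}_{\mc O_L/\Z_p}M_2$. For any $\Z_p$-algebra $R$, the lattice defines a functor $\mc N_0$ from locally free $\mc O_L\otimes R$-modules of rank two to locally free $R$-modules. It is functorial for all linear maps, commutes with base change, and sends a scalar to its norm.

Let $(\mf M,\varphi)$ be the prismatic Dieudonn\'e crystal of $\tilde{\mc H}$, see Theorem \ref{thm-bt} (2). Write $\mc O_\Delta$ for the prismatic structure sheaf and $\mc I$ for its distinguished ideal. The crystal $\mf M$ is locally free of rank two over $\mc O_L\otimes\mc O_\Delta$, by Nakayama's lemma and the same assertion for the Dieudonn\'e modules of the geometric fibres. Since $\tilde{\mc H}$ has dimension one, the determinant of $\varphi$ over $\mc O_\Delta$ generates $\mc I$. Locally, let $\varphi'$ be the adjugate of $\varphi$ over $\mc O_L\otimes\mc O_\Delta$. Then
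\[
\mc N_0(\varphi)\,\mc N_0(\varphi')=\mr{Nm}\bigl(\det\nolimits_{\mc O_L\otimes\mc O_\Delta}\varphi\bigr)=\det\nolimits_{\mc O_\Delta}\varphi .
\]
So the cokernel of $\mc N_0(\varphi)$ is killed by $\mc I$. By Theorem \ref{thm-bt} (2), for every \'etale $\Z_p$-local system $U$ on $\mf C$, the crystal $\mc N_0(\mf M)\otimes U$ comes from a $p$-divisible group $\mc G(U)$ over $\mf C$, functorially in $U$.

The unit-root object $\mc U_C$ is an \'etale $\Q_p$-local system on $C$. Choose a lattice $U$ in it, and extend $U$ to $\mf C$ in the unique way. The isocrystal of $\mc G(U)_C$ is $\mc N(\mc E_C)\otimes\mc U_C\cong\mc M_C$. By Theorem \ref{thm-bt} (1), there is an abelian scheme $\mc A'$ over $C$, isogenous to $\mc A_C$, with $\mc A'[p^\infty]\cong\mc G(U)_C$. The Serre--Tate theorem lifts $\mc A'$ to a formal abelian scheme over $\mf C$.

It remains to lift a polarisation. A multiple of the pairing (\ref{eq-dual}) is defined on the lattice. It gives a Frobenius equivariant pairing on $\mc N_0(\mf M)$ with values in the norm of $\det\mf M$, and this pairing is perfect after inverting $p$. The norm of $\det\mf M$ has rank one and its Frobenius generates $\mc I$. So it is the crystal of a twist of $\mu_{p^\infty}$ by an \'etale character. The character is trivial, since $\det\mc E_C$ is constant and $k$ is algebraically closed. Hence the dual of $\mc G(U)$ is isogenous to $\mc G(U^\vee)$ over $\mf C$.

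Under this isogeny, Proposition \ref{prop-dec} (3) says that a polarisation of $\mc A'$ is induced by a morphism of \'etale $\Q_p$-local systems on $C$. Such a morphism extends to $\mf C$. So a multiple of the polarisation lifts to $\mc G(U)$, and then to the formal abelian scheme by Serre--Tate. It provides a relatively ample line bundle. An ample line bundle on $C$ lifts to $\mf C$, and Grothendieck's existence theorem completes the proof.
\end{proof}

Put $\Omega=W(k)[1/p]$. Since $k$ is countable, we may fix an isomorphism $\bar\Omega\cong\C$.

\begin{thm}\label{thm-mum}
Let $A$ be a fourfold of Mumford type over $K$. There is an abelian scheme $\tilde A$ over the ring of integers of a finite extension of $\Omega$, with special fibre isogenous to $A_k$, whose Mumford--Tate group satisfies
\[
\mr{MT}(\tilde A_\C)\otimes\Ql=G(A).
\]
\end{thm}
\begin{proof}
Lift $\eta$ to $\tilde\eta\in\tilde C(\mc O)$, and let $\tilde A$ be the fibre of $\tilde{\mc A}$ at $\tilde\eta$. The specialisation map $\pi_1(\tilde C_\C)\to\pi_1(C)$ is surjective. So the algebraic monodromy group of $\tilde{\mc A}_\C$ has identity component $S(A)$ after extending scalars to $\Ql$. Its Lie algebra is a subvariation of Hodge structure of $\End(H^1)$, see \cite{and}. It is therefore normalised by the Mumford--Tate group of every fibre. The normaliser of $S(A)$ has identity component $\Gm\cdot S(A)=G(A)$, so $\mr{MT}(\tilde A_\C)\otimes\Ql\subset G(A)$. The opposite inclusion holds for any lift, by Deligne's theorem on absolute Hodge classes; see \cite[\S1.1]{bj}.
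\end{proof}

\begin{rmk}
The cases $n=1,2,3$ give the generic slopes $\{0^4,1^4\}$, $\{0^2,(\frac12)^4,1^2\}$ and $\{0,(\frac13)^3,(\frac23)^3,1\}$. The field $L$ is allowed to be ramified.
\end{rmk}

\section{The Tate conjecture}\label{sec4}

\subsection{Motivic Galois groups}

For a polarised abelian variety $A$ over $K$, let $\Gmot(A)\subset\mr{GSp}(H(A))$ be the subgroup fixing all algebraic classes on all powers of $A_k$. It contains $G(A)$.

The Lefschetz standard conjecture holds for abelian varieties by Lieberman's theorem, and the Hodge standard conjecture holds by Theorem \ref{thm-cycles} (2). So homological and numerical equivalence agree on them, and their motives generate a semisimple Tannakian category; see \cite{and2}. Consequently the invariants of $\Gmot(A)$ are spanned by algebraic classes, and the projections $\Gmot(A\times A')\to\Gmot(A)$ are surjective. The Tate conjecture for all powers of $A$ over all finite extensions of $K$ is thus equivalent to $G(A)=\Gmot(A)$. This equality holds for constant $A$, again by Theorem \ref{thm-cycles} (2).

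\begin{defn}
A character of $\Gmot(A)$ is \emph{constant} if, for some constant abelian variety $A_0$, its pullback to $\Gmot(A\times A_0)$ factors through $\Gmot(A_0)$.
\end{defn}

The constant characters form a group containing $\mu$.

\begin{lem}\label{lem-const}
A constant character of $\Gmot(A)$ which is trivial on $G(A)$ is trivial.
\end{lem}
\begin{proof}
The corresponding character of $\Gmot(A_0)$ is trivial on the image of $G(A\times A_0)$. This image is $G(A_0)=\Gmot(A_0)$.
\end{proof}

\subsection{Determinants}

The next lemma uses a generic filtration, as in \cite{fr}. For simple fourfolds, more precise lifting results are proved in \cite{bj}.

\begin{lem}\label{lem-lift}
Let $B$ be a polarised abelian variety of dimension $g$ over $k$. Let $E_0\subset\End^0(B)$ be an imaginary quadratic field stable under the Rosati involution. Up to isogeny, $B$ lifts with its polarisation and its $E_0$-action to the ring of integers of a finite extension of $\Omega$. If $p$ does not split in $E_0$, the lift can be chosen of signature $(\lceil g/2\rceil,\lfloor g/2\rfloor)$.
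\end{lem}
\begin{proof}
By Serre--Tate and Grothendieck's existence theorem, it suffices to lift the $p$-divisible group with these structures, up to isogeny. If $p$ splits, this group is isogenous to $\mc G\times\mc G^t$ with the standard structures, and any lift of $\mc G$ will do.

Suppose that $p$ does not split, and put $a=\lceil g/2\rceil$ and $b=\lfloor g/2\rfloor$. Let $\mc D$ be the isocrystal of $B$, and put $\Omega_1=\Omega\cdot\sigma(E_0)$ for an embedding $\sigma$ of $E_0$. Then $\mc D\otimes\Omega_1=\mc D_\sigma\oplus\mc D_{\bar\sigma}$, and the two summands are isotropic and dual to each other. Over a finite extension of $\Omega_1$, choose a subspace $P$ of $\mc D_\sigma$ of dimension $a$ whose Pl\"ucker coordinates are linearly independent over $\Omega_1$. For example, take the graph of a matrix whose entries are rapidly increasing powers of an element of large degree. Let $P^\perp\subset\mc D_{\bar\sigma}$ be its annihilator, and put $\mr{Fil}^1=P\oplus P^\perp$. This subspace is Lagrangian and $E_0$-stable.

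Suppose that this filtered isocrystal is not weakly admissible. Let $\mc D'$ be its maximal destabilising subobject for the degree $t_H-t_N$. It is $E_0$-stable and semistable of positive degree. The polarisation maps it to $\mc D'^\vee(-1)$, which is semistable of negative degree. So this map is zero, and $\mc D'$ is isotropic. Since $E_0\otimes\Q_p$ is a field, the components $\mc D'_\sigma$ and $\mc D'_{\bar\sigma}$ have the same dimension, which is therefore at most $b$.

By the choice of $P$, it meets no $\Omega_1$-rational subspace of dimension $b$, and $P^\perp$ meets none of dimension $a$. Hence $t_H(\mc D')=0\leq t_N(\mc D')$, a contradiction. So the filtration is weakly admissible. By \cite{cf} and \cite[Cor. 2.2.6]{kis} it comes from a $p$-divisible group. The $E_0$-action and the polarisation lift up to isogeny because they respect the filtration.
\end{proof}

\begin{prop}\label{prop-det}
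Let $B$ and $E_0$ be as in Lemma \ref{lem-lift}, with $B$ non-constant. Suppose that $g\in\{3,4\}$, or that $g=5$ and $p$ does not split in $E_0$. Then the determinant of each $E_0$-eigenspace of $H(B)$ is a constant character of $\Gmot(B)$.
\end{prop}
\begin{proof}
Let $\tilde B$ be a lift as in Lemma \ref{lem-lift}, of signature $(a,b)$ with $a\geq b$. If $b=0$, then $\tilde B$ is isogenous to a power of a CM elliptic curve, and $B$ is constant. So $b\geq1$ and $a\in\{2,3\}$.

Let $\tilde A_0$ be an elliptic curve with good reduction and with an $E_0$-action of signature $(0,1)$. Then $\tilde B\times\tilde A_0^{a-b}$ is of Weil type and has dimension $2a$. If $a=3$, then $a>b$. Rescaling the polarisation on one elliptic factor by a positive rational number, we can then make the discriminant equal to $-1$. In both cases the Weil classes are algebraic by Theorem \ref{thm-cycles} (1).

Specialise these classes, and let $A_0$ be the reduction of $\tilde A_0$. For each embedding $\sigma$ of $E_0$, the line $\det H(B)_\sigma\otimes H(A_0)_\sigma^{\otimes(a-b)}(a)$ is then fixed by $\Gmot(B\times A_0)$.
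\end{proof}

\subsection{Cycles on powers of fourfolds of Mumford type}

The relation between Mumford fourfolds and Kuga--Satake varieties is due to Galluzzi \cite{gal}. The device of changing the quadratic form to obtain algebraic endomorphisms is related to Varesco's work on Hodge similarities \cite{var}.

\begin{prop}\label{prop-mum}
If $B$ is of Mumford type, then $\Gmot(B)=G(B)$.
\end{prop}
\begin{proof}
Let $\tilde B$ be the complex fibre of a lift given by Theorem \ref{thm-mum}. Algebraic classes specialise, so it suffices to prove the Hodge conjecture for the powers of $\tilde B$.

Put $H=H^1(\tilde B,\Q)$, and let $\mf t\subset\End(H)$ be the derived Lie algebra of $\mr{MT}(\tilde B)$. It is a form of $\mf{sl}_2$ over a totally real cubic field $F$, noncompact at exactly one real place. As a Hodge structure it is irreducible, with Hodge numbers $(1,7,1)$ and endomorphism algebra $F$; see \cite{gal,mz}.

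Let $\kappa$ be the Killing form of $\mf t$ over $F$, and put $q_a=\mr{Tr}_{F/\Q}(a\kappa)$ for $a\in F^\times$. Choose $a$ totally positive and not in $\Q^\times F^{\times2}$. The form $q_a$ has signature $(2,7)$, so it embeds in the rational K3 lattice. By surjectivity of the period map, $(\mf t(-1),q_a)$ is the rational transcendental cohomology of a projective K3 surface $Y$.

The spin representation of $\mr{Spin}_9$ restricts on $\SL_2^3$ to two copies of the triple tensor product. So $\mr{MT}(\tilde B)$ acts on the even Clifford algebra of $(\mf t,q_a)$ by a multiple of $H$, and this action defines the Kuga--Satake Hodge structure. Thus the Kuga--Satake variety of $Y$ is isogenous to a power of $\tilde B$.

The standard conjectures hold for products of complex surfaces and abelian varieties. So the motives of $Y$ and $\tilde B$ generate a semisimple Tannakian category. The motive $h^2$ of a power of $\tilde B$ is a summand of a sum of copies of $h^1(\tilde B)^{\otimes2}$. Hence Theorem \ref{thm-cycles} (3) gives a nonzero morphism of motives from the twisted transcendental motive of $Y$ to $\End(h^1(\tilde B))$. The Hodge structure $\mf t$ occurs once in $\End(H)$. So this morphism is multiplication by some $b\in F^\times$ followed by the inclusion of $\mf t$.

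It follows that the motivic Galois group of $\tilde B$ preserves $\mf t\subset\End(H)$ and the form $q_{a/b^2}$. It also preserves the trace form of $\End(H)$, whose restriction to $\mf t$ is a rational multiple of $q_1$. Therefore it commutes with $a/b^2$. This element is not rational, so it generates $F$. The motivic Galois group thus normalises each of the three simple ideals of $\mf t_\C$. As all automorphisms of $\mf{sl}_2$ are inner and $H_\C$ is irreducible, it is contained in $\mr{MT}(\tilde B)$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm-tate}
Let $A$ be an abelian variety of dimension at most five over a finitely generated field $K$ of characteristic $p$, and let $\ell\neq p$. For all $m\geq1$ and $i\geq0$, the space
\[
H^{2i}(A^m_{\bar K},\Q_\ell(i))^{\Gal(K^{\mr{sep}}/K)}
\]
is spanned by classes of algebraic cycles on $A^m$.
\end{thm}
\begin{proof}
Cycles over a finite extension can be pushed forward to $K$, so it suffices to prove $G(A)=\Gmot(A)$. Isogenies and repeated factors do not affect this equality. We may therefore assume that $A=A_0\times\prod_jB_j$, where $A_0$ is constant and the $B_j$ are non-constant, simple and pairwise non-isogenous.

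Let $\mr{Lef}(B_j)$ be the commutant of $\End^0(B_j)$ in $\mr{GSp}(H(B_j))$, unless $B_j$ is of Mumford type. In that case put $\mr{Lef}(B_j)=G(B_j)$. Let $\Lambda$ be the subgroup of $\Gmot(A_0)\times\prod_j\mr{Lef}(B_j)$ on which all multipliers agree. By Proposition \ref{prop-mum},
\[
S(A)\subset G(A)\subset\Gmot(A)\subset\Lambda .
\]
By Theorem \ref{thm-class}, $S(A)$ is the common kernel in $\Lambda$ of the following characters: $\mu$, the characters of the torus $\Gmot(A_0)$, and the characters $\det V_\sigma$ for the factors in cases (b), (c) and (d). So $\Lambda/S(A)$ is diagonalisable, and $G(A)$ is cut out in $\Lambda$ by characters which are monomials in these. Let $\chi$ be such a monomial, trivial on $G(A)$. By Lemma \ref{lem-const}, it is enough to show that $\chi$ is constant on $\Gmot(A)$.

In cases (b) and (c), $V_\sigma$ is isomorphic to an eigenspace for an imaginary quadratic field $E_0\subset D$ stable under the Rosati involution. So Proposition \ref{prop-det} shows that all the generators are constant, except in the following two situations. We treat them using the group $\Gamma$ and the slope $s$ of section \ref{sec2}.

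\emph{First situation: $A$ is a simple fivefold and $p$ splits in $E_0$.} Write $\chi=(\det V_\sigma)^u\mu^v$. The slope $t$ of $\det V_\sigma$ is an integer, being the dimension of a factor of the $p$-divisible group of $\mc A_x$. Since $\chi$ is trivial in $\Gamma$, its weight $5u+2v$ and its slope $tu+v$ both vanish. Hence $u=v=0$.

\emph{Second situation: $A$ has a factor $B$ in case (d).} Then $A_0$ is zero or an elliptic curve, and any other factor is in case (a). Let $\sigma_1,\sigma_2,\bar\sigma_1,\bar\sigma_2$ be the embeddings of the quartic field $E$, and put $d_i=\mu^{-1}\det V_{\sigma_i}$. As $\chi$ has weight zero, we can write
\[
\chi=d_1^{m_1}d_2^{m_2}\varepsilon^{m_0},
\]
where $\varepsilon$ is trivial unless $A_0$ is an ordinary elliptic curve. In that case $\varepsilon=\alpha^2\mu^{-1}$ for a weight $\alpha$ of $H(A_0)$. The character $\varepsilon$ is constant. In $\Gamma$ it has integral slope, and it is an element of norm one in a quadratic field. Also $d_i=\sigma_i(d_0)$ in $\Gamma$ for some $d_0\in E$ with $d_0\bar d_0=1$. We saw in the proof of Proposition \ref{prop-simple} that $d_i\neq1$. Put $\gamma=d_1^{m_1}d_2^{m_2}\in\Gamma$, so that $\gamma=\varepsilon^{-m_0}$.

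Suppose that $E$ is not biquadratic. There is $\tau\in\Gal(\bar\Q/\Q)$ with $\tau\sigma_1=\sigma_2$ and $\tau\sigma_2=\bar\sigma_1$. Then $\tau^2$ fixes $\varepsilon$ and inverts $\gamma$, so $\gamma=1$. Applying $\tau$ gives $d_2^{m_1}d_1^{-m_2}=1$, whence $d_1^{m_1^2+m_2^2}=1$. So $m_1=m_2=0$, and $\chi$ is constant.

Suppose that $E$ is biquadratic. Proposition \ref{prop-det}, applied to its two imaginary quadratic subfields, shows that the characters $d_1d_2$ and $d_1/d_2$ are constant. So we are done if $m_1+m_2$ is even. Assume that it is odd. Complex conjugation inverts $d_1$, $d_2$ and $\varepsilon$. Hence, after interchanging $\sigma_2$ and $\bar\sigma_2$ if necessary, there is $\tau$ which swaps $\sigma_1$ with $\sigma_2$ and fixes $\varepsilon$. From $\tau\gamma=\gamma$ we get $(d_1/d_2)^{m_1-m_2}=1$, so $d_1=d_2$ in $\Gamma$.

Thus $d_0$ lies in the imaginary quadratic subfield $E_0$ on which $\sigma_1$ and $\sigma_2$ agree. By Lemma \ref{lem-slope} (1) we have $s(d_1)\neq0$, so $p$ splits in $E_0$. The total slope $2+2s(d_1)$ of $V_{\sigma_1}\oplus V_{\sigma_2}$ is then an integer. So is $(m_1+m_2)s(d_1)=-m_0s(\varepsilon)$. Since $m_1+m_2$ is odd, $s(d_1)$ is an integer, hence equal to $\pm1$. Then the slopes of $V_{\sigma_1}$ and $V_{\sigma_2}$ are all $0$ or all $1$. So every root of $S(B)$ has slope zero, contrary to Lemma \ref{lem-slope} (1). This excludes the odd case and finishes the proof.
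\end{proof}

\appendix
\section{Appendix: Results from the literature}

We state here the main external results used above.

\subsection{Algebraic cycles}

\begin{thm}\label{thm-cycles}
\begin{enumerate}[(1)]
\item For every imaginary quadratic field, the Weil classes are algebraic on all complex abelian fourfolds of Weil type, and on all polarised abelian sixfolds of Weil type of discriminant $-1$.
\item The Tate conjecture holds for abelian varieties over finite fields. The Hodge standard conjecture holds for abelian varieties in every characteristic.
\item For a projective complex K3 surface $Y$ with Kuga--Satake variety $Z$, the Kuga--Satake embedding of the transcendental cohomology of $Y$ into $H^2(Z\times Z,\Q)$ is induced by an algebraic cycle.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is due to Markman \cite{mar}. Part (2) is deduced in \cite{oai1} from the Hodge conjecture for CM abelian varieties, which is proved there; the implications are due to Milne. Part (3) is the main theorem of \cite{oai2}.
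\end{proof}

\subsection{Isocrystals and $p$-divisible groups}

\begin{thm}\label{thm-isoc}
Let $X$ be a smooth geometrically connected variety over $\F_q$, and fix an isomorphism $\Ql\cong\Qp$.
\begin{enumerate}[(1)]
\item The overconvergent $F$-isocrystal of an abelian scheme over $X$ is semisimple. Its monodromy group is connected if the $\ell$-adic one is. In that case the two groups are isomorphic, together with their tautological representations.
\item Let $\mc V$ be an irreducible lisse $\Ql$-sheaf on $X$ with determinant of finite order. There is an irreducible overconvergent $F$-isocrystal with the same Frobenius polynomials as $\mc V$. Every conjugate of these polynomials by an automorphism of $\Ql$ is also realised by an irreducible lisse sheaf.
\end{enumerate}
\end{thm}
\begin{proof}
For part (1), see \cite{pal} for curves and \cite{dad}, especially Theorem 1.2.1, in general. The first assertion of part (2) is due to Abe \cite{abe} for curves and to Kedlaya \cite{ked2} in general. The second is due to L.~Lafforgue and Drinfeld, see \cite{dri2}.
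\end{proof}

\begin{thm}\label{thm-bt}
\begin{enumerate}[(1)]
\item Let $C$ be a smooth curve over a perfect field. Contravariant Dieudonn\'e theory is an anti-equivalence between $p$-divisible groups over $C$ up to isogeny and convergent $F$-isocrystals on $C$ with all slopes in $[0,1]$.
\item Let $\mf C$ be a smooth formal curve over $\mc O$. Prismatic Dieudonn\'e theory is an anti-equivalence between $p$-divisible groups over $\mf C$ and finite locally free prismatic crystals $\mf M$ with a map $\varphi:\varphi^*\mf M\to\mf M$ whose cokernel is killed by $\mc I$. It is compatible with duality, and with crystalline Dieudonn\'e theory on the special fibre.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) combines de Jong's equivalence \cite{dj} with Katz's construction of lattices, see \cite[\S5]{kp}.

Part (2) is proved in \cite[\S4]{alb} for \emph{admissible} crystals over any quasi-syntomic base. Admissibility is local for the quasi-syntomic topology, and it is automatic over perfectoid rings. Locally $\mf C$ is \'etale over $\mr{Spf}\,\mc O\langle T^{\pm1}\rangle$, and adjoining all $p$-power roots of $\pi$ and $T$ gives a perfectoid quasi-syntomic cover. So admissibility is automatic here, by the argument used for complete regular local rings in \cite[\S5]{alb}.
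\end{proof}

\end{document}
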